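\documentclass[12pt,oneside,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Hm}{\mathcal{H}^1}
\newcommand{\e}{\mathbf{e}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Non-concentration of nodal length on smooth surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
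On every closed $C^\infty$ surface, the doubling index of a Laplace eigenfunction at the wavelength scale is shown to exceed $t$ only on a set of area $O(t^{-2})$, uniformly in the eigenvalue. The exponent is optimal. It follows that nodal length cannot concentrate: every limit of the normalised nodal measures has a density, which lies in weak $L^2$. We also show that this density is at least $1/\pi$, the best possible constant. The density is bounded on negatively curved surfaces, and constant whenever Berry's random wave conjecture holds. The main step is a deterministic anti-concentration inequality, proved by sliding cones onto the logarithm of the amplitude of the eigenfunction.
\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected $C^\infty$ Riemannian surface with Gaussian curvature $K$, and let $\phi\not\equiv0$ be a real eigenfunction,
\[
\Delta\phi+\lambda^2\phi=0,\qquad \lambda>0.
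\]
We write $Z=\phi^{-1}(0)$ for its \emph{nodal set}, $\V(\phi,E)=\Hm(Z\cap E)$ for the nodal length in $E\subseteq M$, and $\V(\phi)=\V(\phi,M)$. \emph{Yau's conjecture} \cite{Yau} says that $\V(\phi)$ has order of magnitude $\lambda$. It concerns the total mass of the \emph{nodal measure}
\[
\nu_\phi(E):=\lambda^{-1}\V(\phi,E).
\]
A finer problem is to say where this mass lies, that is, to describe the weak limits of $\nu_\phi$ as $\lambda\to\infty$. For chaotic geodesic flows they are expected to be multiples of the area, see \cite{Zel}. The first question is whether a positive proportion of the nodal length can concentrate on a vanishing proportion of the surface.

Locally, nodal length is governed by the \emph{doubling index}
\[
N(x,r):=\log\frac{\sup_{B(x,2r)}|\phi|}{\sup_{B(x,r)}|\phi|}
\]
at the wavelength scale $r=1/\lambda$, where it may be as large as a multiple of $\lambda$. Nazarov, Polterovich and Sodin \cite{NPS} raised the problem of how this index is distributed over a smooth surface, and conjectured that its mean is bounded. Our principal result gives the optimal bound for the whole distribution.

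\begin{thm}\label{thm:main}
There is $C=C(M,g)$ such that, for every eigenfunction $\phi$ and every $t>0$,
\[
\vol\Big\{x\in M:\ \sup_{r\ge1/\lambda}\frac{N(x,r)}{\lambda r}>t\Big\}\le\frac{C}{t^2}.
\]
In particular, for $0<p<2$ the $p$-th moment of $N(\cdot,1/\lambda)$ is bounded independently of $\lambda$.
\end{thm}

On the round sphere the exponent $2$ is attained and the second moment is unbounded. The next theorem answers the concentration question, and complements the answer with a sharp lower bound. We put $K_-=\max(-K,0)$.

\begin{thm}\label{thm:length}
There is $C=C(M,g)$ such that the following hold.
\begin{enumerate}
\item If $E\subseteq M$ is a Borel set and $E^*$ is its $1/\lambda$-neighbourhood, then
\[
\V(\phi,E)\le C\lambda\vol(E^*)^{1/2}.
\]
\item Every eigenfunction satisfies
\[
\V(\phi)\ge\frac{\lambda}{\pi}\vol(M)-\frac1{4\lambda}\int_MK_-.
\]
\item Every weak limit of nodal measures $\nu_{\phi_j}$, with $\lambda_j\to\infty$, is absolutely continuous with respect to area. Its density $\varrho$ satisfies
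\[
\varrho\ge\frac1\pi\ \text{ a.e.},\qquad \vol\{\varrho>t\}\le\frac C{t^2}\ \text{ for all }t>0.
\]
\end{enumerate}
\end{thm}

The exponents $1/2$ and $2$ and the constant $1/\pi$ cannot be improved, see Appendix \ref{sec:sphere}.

We turn to the chaotic case. Let $F$ be the centred Gaussian field on $\R^2$ with covariance $J_0(|y-y'|)$. Given a point $x\in M$ and an orthonormal frame at $x$, put
\[
F_x(y)=\phi(\exp_x(y/\lambda)),\qquad |y|\le1.
\]
Following \cite{ABL,Ing}, we say that a sequence of suitably normalised eigenfunctions satisfies \emph{Berry's conjecture} \cite{Berry} if, for every non-empty open $U\subseteq M$, the function $F_x$ converges to $F$ in distribution in the $C^2$ topology when $x\in U$ and the frame are drawn uniformly.

\begin{thm}\label{thm:chaos}
Let $\phi_j$ be eigenfunctions with $\lambda_j\to\infty$.
\begin{enumerate}
\item Suppose that, for every non-empty open $U\subseteq M$,
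\begin{equation}\label{eq:nodecay}
\log\frac{\sup_M|\phi_j|}{\sup_U|\phi_j|}=o(\lambda_j).
\end{equation}
Then every weak limit of $\nu_{\phi_j}$ has density $1/\pi\le\varrho\le C(M,g)$. If $K<0$ everywhere, this applies to every sequence of eigenfunctions.
\item If the sequence satisfies Berry's conjecture, then $\nu_{\phi_j}\to\frac1{2\sqrt2}\vol$ weakly. In particular,
\[
\V(\phi_j)=\frac{\vol(M)}{2\sqrt2}\,\lambda_j+o(\lambda_j).
\]
\end{enumerate}
\end{thm}

Part (2) is an implication only: we prove nothing about Berry's conjecture itself.

\subsection*{Some conventions}
The letters $C,c$, and the constants implicit in $\lesssim$ and $O(\cdot)$, depend only on $(M,g)$ unless we say otherwise. Since the spectrum is discrete, $\lambda\gtrsim1$. The distance on $M$ is $d$, we abbreviate $d_x=d(x,\cdot)$, and $B(x,r)$ is a geodesic disc. Integrals over $M$ are taken with respect to area, and integrals over $Z$ with respect to length.

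\section{Discussion}

\subsection{Survey of the literature}
For real analytic metrics, Donnelly and Fefferman \cite{DF1} proved Yau's conjecture, and showed that the doubling index is bounded on most wavelength balls. For smooth surfaces, the bound $\V(\phi)\lesssim\lambda^{3/2}$ is due to Donnelly--Fefferman \cite{DF2} and Dong \cite{Dong}, and Logunov--Malinnikova \cite{LM} lowered the exponent slightly. Roy-Fortin \cite{RF} showed that $\V(\phi)\lesssim\lambda$ is equivalent to boundedness of the mean doubling index at the wavelength scale.

A recent series of preprints by OpenAI contains smooth counterexamples to Yau's upper bound in dimensions three and four \cite{OAI}. We understand that the same series announces the bound $\V(\phi)\lesssim\lambda$ on smooth surfaces. We have not consulted that proof and do not use it. The bound is the case $E=M$ of Theorem \ref{thm:length}(1), and we claim no priority for this case. It is a first moment estimate, and by itself it is compatible with singular limits of $\nu_\phi$. To our knowledge, no moment of order $p>1$ had been bounded on general smooth surfaces.

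For gradients of harmonic functions on surfaces, Foster \cite{Fos} proved a sharp quadratic bound for the area of the superlevel sets of the frequency. For eigenfunctions, the effective singular set estimates of Naber--Valtorta \cite{NV} have constants exponential in $\lambda^2$. Nearly sharp and sharp bounds for the Hausdorff measure of critical sets of Euclidean harmonic functions have recently appeared in \cite{SZ,Crit}. Nodal length asymptotics for certain deterministic eigenfunctions of the flat torus were obtained by Sartori \cite{Sar}, using arithmetic information.

The lower bound $\V(\phi)\gtrsim\lambda$ goes back to Br\"uning \cite{Bru}. Savo \cite{Savo} obtained $\V(\phi)\ge\frac1{11}\lambda\vol(M)$ when $K\ge0$ or $\lambda$ is large, and Gichev \cite{Gic} found a better constant on the round sphere. Theorem \ref{thm:length}(2) gives the optimal one.

\subsection{Orders of vanishing}
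Let $S=\{\phi=|\nabla\phi|=0\}$, and let $m_p$ be the order of vanishing of $\phi$ at $p\in S$. It is known that $m_p\lesssim\lambda$ \cite{DF1} and that $\sum_p(m_p-1)\lesssim\lambda^2$ \cite{DF2,Dong}. Our argument gives an inequality that contains both.

\begin{cor}\label{cor:orders}
Every eigenfunction satisfies $\sum_{p\in S}(m_p-1)^2\lesssim\lambda^2$.
\end{cor}

Up to the constant, this is what B\'ezout's theorem gives for the singular points of a reduced algebraic curve of degree $\lambda$.

\subsection{The method and its sources}
The plan comes from the work of Kabluchko, Sartori and Wigman \cite{KSW} on non-Gaussian random band-limited functions on analytic manifolds. They write the nodal volume as the mean of a local quantity, which they dominate by the logarithm of the ratio between a local supremum and the value at the centre. An anti-concentration inequality for the central value then gives uniform integrability, and so turns convergence in distribution into convergence of means.

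Here $\phi$ is fixed, and the centre $x$ is the only random object. As the central value we take the amplitude $(|\nabla\phi|^2+\lambda^2\phi^2)^{1/2}$, which is the length of the gradient of the harmonic lift $\phi(x)e^{\lambda t}$ at $t=0$. Independence and analytic continuation, on which \cite{KSW} relies, are both unavailable, so anti-concentration must come from the equation.

Let $v$ be the logarithm of the amplitude. In general one only has $\Delta v\ge-C\lambda^2$, which is the type of estimate used in \cite{Dong}. In section \ref{sec:contact} we improve this to $\Delta v\ge-C\lambda/L$ at points where a steep cone, with vertex at distance $L$, touches $v$ from above. In section \ref{sec:anti} we vary both the vertex and the slope of the cone, and the area formula produces the exponent $2$.

Several ingredients are borrowed. The amplitude is a classical $P$-function, and identities like Lemma \ref{lem:laplace} belong to the theory of Payne and Philippin, see \cite{Spe}. Formula \eqref{eq:dong} is a version of Dong's \cite{Dong}. Sliding test functions is the Alexandrov--Bakelman--Pucci method. We were guided by its Riemannian form \cite{Cab}, and by its use for equations that hold only where the gradient is large \cite{IS}. Lemma \ref{lem:partial} uses H\"ormander's weighted norms \cite{Hor}. Formula \eqref{eq:exact} was suggested by the method of interior parallels \cite{PW,Savo}.

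\section{Preliminaries}

\subsection{Standard facts}\label{sec:facts}
The set $S$ is finite and $Z\setminus S$ is a smooth curve. In suitable normal coordinates $z\in\mathbb C$ at $p\in S$,
\begin{equation}\label{eq:bers}
\phi=c_p\operatorname{Re}z^{m_p}+O_\phi(|z|^{m_p+1}),\qquad c_p\neq0,\quad m_p\ge2.
\end{equation}
This expansion may be differentiated, and near $p$ the set $Z$ consists of $m_p$ arcs crossing at $p$, see \cite{Che}.

Interior elliptic estimates give, for all $y\in M$ and $r>0$,
\begin{equation}\label{eq:gradient}
|\nabla\phi(y)|\lesssim(\lambda+r^{-1})\sup_{B(y,r)}|\phi|.
\end{equation}
We also use the doubling inequality of Donnelly and Fefferman \cite{DF1}, which holds for $C^\infty$ metrics:
\begin{equation}\label{eq:DF}
N(x,r)\lesssim\lambda\qquad\text{for all }x\in M,\ r>0.
\end{equation}

Finally, there is $r_0\in(0,1)$, less than half the injectivity radius, with the following property. For every $y\in M$ and every unit vector $\n\in T_yM$, there are coordinates $z=(z_1,z_2)$, $|z|\le r_0$, centred at $y$, in which $\partial_1=\n$ at the origin and
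\begin{equation}\label{eq:chart}
g=q(z)|dz|^2,\qquad q(0)=1,\quad\nabla q(0)=0,\quad\tfrac14\le q\le4,\quad\|q\|_{C^7}\lesssim1.
\end{equation}
To obtain them, take a finite atlas of isothermal charts and substitute a complex polynomial $z_0+az+bz^2$. The coefficient $a$ fixes $q(0)$ and the direction of $\partial_1$, and $b$ cancels $\nabla q(0)$. The Christoffel symbols then vanish at the origin.

\subsection{The amplitude}
Put
\[
P=|\nabla\phi|^2+\lambda^2\phi^2,\qquad v=\tfrac12\log P.
\]
The function $v:M\to[-\infty,\infty)$ is continuous, and it is smooth off $S$. There
\begin{equation}\label{eq:gradv}
P\,\nabla v=(\nabla^2\phi+\lambda^2\phi\,\mathrm{Id})\nabla\phi.
\end{equation}
By \eqref{eq:bers}, near $p\in S$ we have
\begin{equation}\label{eq:nearS}
\nabla v=(m_p-1)\frac z{|z|^2}+O_\phi(1),\qquad\frac{\lambda|\phi|}{\sqrt P}=O_\phi(|z|).
\end{equation}

\begin{lem}\label{lem:laplace}
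Wherever $\nabla\phi\ne0$,
\begin{equation}\label{eq:laplace}
\Delta v=\frac{2\lambda^2\phi\,\big(\phi|\nabla v|^2-\nabla\phi\cdot\nabla v\big)}{|\nabla\phi|^2}+K\frac{|\nabla\phi|^2}P.
\end{equation}
\end{lem}

\begin{proof}
Bochner's formula gives $\frac12\Delta P=|\nabla^2\phi|^2-\lambda^4\phi^2+K|\nabla\phi|^2$. Take an orthonormal frame whose first vector is $\nabla\phi/|\nabla\phi|$, and let $(b_1,b_2)$ be the components of $P\nabla v/|\nabla\phi|$. By \eqref{eq:gradv} and the eigenvalue equation,
\[
\phi_{11}=b_1-\lambda^2\phi,\qquad\phi_{12}=b_2,\qquad\phi_{22}=-b_1.
\]
Hence
\[
\tfrac12\Delta P=2(b_1^2+b_2^2)-2\lambda^2\phi\,b_1+K|\nabla\phi|^2
=\frac{2P^2|\nabla v|^2-2\lambda^2\phi P\,\nabla\phi\cdot\nabla v}{|\nabla\phi|^2}+K|\nabla\phi|^2.
\]
Insert this into $\Delta v=\Delta P/(2P)-2|\nabla v|^2$, and use $P-|\nabla\phi|^2=\lambda^2\phi^2$.
\end{proof}

\section{Nodal length and the doubling index}

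All our upper bounds pass through the \emph{maximal slope}
\[
D(x):=\sup_{y\ne x}\frac{(v(y)-v(x))_+}{d(x,y)},
\]
with $D=\infty$ on $S$. It is lower semicontinuous, and $|\nabla v|\le D$ off $S$. By definition, $\lambda|\phi|\le e^{v(x)+2rD(x)}$ on $B(x,2r)$. By \eqref{eq:gradient}, $e^{v(x)}\lesssim\lambda\sup_{B(x,r)}|\phi|$ if $r\ge1/\lambda$. Therefore
\begin{equation}\label{eq:ND}
N(x,r)\le2rD(x)+C\qquad(r\ge1/\lambda).
\end{equation}

In this section we express the nodal length in terms of $v$. Off $Z$, put
\[
s=\frac{\lambda|\phi|}{\sqrt P}\in(0,1],\qquad\e=\frac{\nabla|\phi|}{\sqrt P},
\]
so that $|\e|^2=1-s^2$. Define
\[
a(s)=\frac{\arccos s}{\sqrt{1-s^2}},\qquad
\beta(s)=\frac{(a^2-1)(1-s^2)}2,\qquad
\omega(s)=\frac{s(a-s)}{1-s^2}.
\]
The function $a$ is smooth on $[0,1]$, with $1\le a\le\pi/2$, and differentiation gives
\begin{equation}\label{eq:ode}
(1-s^2)a'=as-1,\qquad(sa)'=\frac{a-s}{1-s^2},\qquad\beta'=s-a.
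\end{equation}
Thus $0\le\omega(s)\lesssim s$ and $0\le\beta(s)\le\beta(0)=\frac{\pi^2}8-\frac12<\frac\pi4$.

\begin{prop}\label{prop:formulas}
For every Lipschitz function $\chi$ on $M$,
\begin{equation}\label{eq:dong}
2\int_Z\chi=\int_M\chi\,(\lambda s+\e\cdot\nabla v)-\int_M\e\cdot\nabla\chi.
\end{equation}
Moreover, with $X=\lambda a(s)\,\e-\frac12(a(s)^2-1)\nabla v$,
\begin{equation}\label{eq:exact}
\begin{split}
\pi\lambda\int_Z\chi={}&\int_M\chi\,\big(\lambda^2+\omega(s)|\nabla v|^2+\beta(s)K\big)\\
&+2\pi\beta(0)\sum_{p\in S}(m_p-1)\chi(p)-\int_MX\cdot\nabla\chi.
\end{split}
\end{equation}
\end{prop}

\begin{proof}
On $M\setminus Z$ we have
\begin{equation}\label{eq:first}
\nabla s=\lambda\e-s\nabla v,\qquad\dv\e=-\lambda s-\e\cdot\nabla v.
\end{equation}
Where also $\nabla\phi\ne0$, identity \eqref{eq:laplace} reads $\Delta v=-\frac{2s\,\nabla s\cdot\nabla v}{1-s^2}+(1-s^2)K$, that is,
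\[
\dv\frac{\nabla v}{1-s^2}=K.
\]
Together with \eqref{eq:ode} and \eqref{eq:first}, this gives
\begin{align*}
\dv(\lambda a\,\e)&=-\lambda^2-\lambda(sa)'\,\e\cdot\nabla v,\\
\dv\Big(\beta\,\frac{\nabla v}{1-s^2}\Big)&=\beta K-(sa)'\big(\lambda\,\e\cdot\nabla v-s|\nabla v|^2\big).
\end{align*}
Subtracting, we obtain
\[
\dv X=-\lambda^2-\omega|\nabla v|^2-\beta K.
\]
The set $\{\nabla\phi\neq0\}$ is dense in $M\setminus Z$, so this holds on all of $M\setminus Z$ by continuity.

Now remove from $M\setminus Z$ the discs $B(p,\eta)$, $p\in S$, and apply the divergence theorem to $\chi\e$ and to $\chi X$. On either side of $Z$, the field $\e$ tends to the unit normal pointing away from $Z$, and $s$ tends to $0$. The field $\nabla v$ is continuous across $Z\setminus S$. So the two sides of $Z$ together contribute $-2\int\chi$ for the first field and $-\pi\lambda\int\chi$ for the second.

As $\eta\to0$, the circle $\partial B(p,\eta)$ contributes $o(1)$ for the first field. By \eqref{eq:nearS}, it contributes $2\pi\beta(0)(m_p-1)\chi(p)+o(1)$ for the second. All the integrands are $O_{\phi,\chi}(1/|z|)$ near $p$, so we may pass to the limit.
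\end{proof}

\section{Almost subharmonicity at contact points}\label{sec:contact}

\begin{defn}
A triple $(x,y,T)$, with $x\ne y$ in $M$ and $T>0$, is a \emph{contact} if $v-Td_x$ attains its maximum over $M$ at $y$. Its \emph{length} is $L=d(x,y)$. Thus $y\notin S$ and
\begin{equation}\label{eq:contact}
v(z)\le v(y)+T\,(d(x,z)-L)\qquad\text{for all }z\in M.
\end{equation}
\end{defn}

This section is devoted to the following estimate.

\begin{prop}\label{prop:contact}
There is $C_0=C_0(M,g)\ge2$ such that every contact with $T\ge C_0\lambda$ satisfies
\[
L\le r_0,\qquad L^2\lesssim\frac\lambda T,\qquad\nabla v(y)=T\nabla d_x(y),\qquad\Delta v(y)\ge-\frac{C\lambda}L.
\]
\end{prop}

We first bound the length of a contact. Then we prove an estimate for solutions that lie below an exponential, and combine it with Lemma \ref{lem:laplace}.

\subsection{The length of a contact}

\begin{lem}\label{lem:short}
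Every contact satisfies
\begin{equation}\label{eq:short}
e^{TL/2}\lesssim\Big(1+\frac1{\lambda L}\Big)\frac{\sup_{B(x,2L)}|\phi|}{\sup_{B(x,L/2)}|\phi|},
\end{equation}
and $L^2\lesssim\lambda/T$.
\end{lem}

\begin{proof}
By \eqref{eq:contact}, $\lambda|\phi|\le e^{v(y)-TL/2}$ on $B(x,L/2)$. By \eqref{eq:gradient} on $B(y,L)\subseteq B(x,2L)$, we have $e^{v(y)}\lesssim(\lambda+L^{-1})\sup_{B(x,2L)}|\phi|$. These two bounds give \eqref{eq:short}. Taking logarithms and using \eqref{eq:DF} twice, we get
\[
TL\lesssim1+\lambda+\frac1{\lambda L}\lesssim\frac\lambda L,
\]
since $\lambda\gtrsim1$ and $L\le\operatorname{diam}M$.
\end{proof}

\subsection{Regularity in one direction}
The function $G$ below may oscillate with frequency $\kappa$ in the second variable. The lemma says that it is nevertheless uniformly smooth in the first. In this subsection $\Delta$ is the Euclidean Laplacian.

\begin{lem}\label{lem:partial}
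Let $1\le\tau\le\kappa\le2\tau$. Suppose that $G$ and $W$ are smooth on the unit disc of $\R^2$, that $\|W\|_{C^7}\le A$, and that
\[
\Delta G+2\tau\,\partial_1G+\kappa^2G=\tau WG.
\]
Then $|\partial_1^2G(0)|\le C_A\sup|G|$, where $C_A$ depends only on $A$.
\end{lem}

\begin{proof}
The operator $\mathcal P=\Delta+2\tau\partial_1+\kappa^2$ has symbol $p(\xi)=\kappa^2-|\xi|^2+2i\tau\xi_1$. Let $\delta(\xi)$ be the distance from $\xi$ to the pair of points $(0,\pm\kappa)$. We claim that
\begin{equation}\label{eq:symbol}
|p(\xi)|\ge\tfrac1{10}(\tau+|\xi|)\,\delta(\xi).
\end{equation}
If $|\xi|\ge2\kappa$, then $|p|\ge\frac34|\xi|^2$, while $\delta$ and $\tau+|\xi|$ are both at most $\frac32|\xi|$. If $|\xi|\le2\kappa$, then $\tau+|\xi|\le5\tau$ and
\[
|p|\ge\tfrac\tau2\big(\big||\xi|-\kappa\big|+2|\xi_1|\big)\ge\tfrac\tau2\big(\big||\xi_2|-\kappa\big|+|\xi_1|\big)\ge\tfrac\tau2\,\delta.
\]
This proves \eqref{eq:symbol}.

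Put $\|f\|_k=\|(1+\delta)^k\widehat f\,\|_{L^2}$. Since $\delta$ is $1$-Lipschitz, $1+\delta(\xi)\le(1+|\xi-\xi'|)(1+\delta(\xi'))$. Young's inequality therefore shows that, for $0\le k\le4$ and $h$ supported in the unit disc,
\begin{equation}\label{eq:mult}
\|hf\|_k\lesssim\big\|(1+|\xi|)^k\widehat h\big\|_{L^1}\|f\|_k\lesssim\|h\|_{C^7}\|f\|_k,
\end{equation}
with absolute constants.

Let $\psi,\tilde\psi$ be smooth cut-off functions in the unit disc, with $\tilde\psi=1$ on the support of $\psi$. Then
\[
\mathcal P(\psi G)=2\dv(G\nabla\psi)+\tau\big(2\partial_1\psi-\tau^{-1}\Delta\psi+W\psi\big)G.
\]
Take Fourier transforms, divide by $\tau+|\xi|$, and use \eqref{eq:symbol}. This gives
\[
\delta\,|\widehat{\psi G}|\lesssim\sum_{i=1}^3\big|\widehat{h_i\tilde\psi G}\big|,
\]
where $h_1=\partial_1\psi$, $h_2=\partial_2\psi$ and $h_3=2\partial_1\psi-\tau^{-1}\Delta\psi+W\psi$. By \eqref{eq:mult}, it follows that $\|\psi G\|_{k+1}\le C_{A,\psi}\|\tilde\psi G\|_k$ for $0\le k\le3$.

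Apply this four times, with fixed nested cut-offs equal to $1$ near the origin. For the innermost one we obtain $\|\psi G\|_4\le C_A\sup|G|$. Finally $|\xi_1|\le\delta(\xi)$, so
\[
|\partial_1^2G(0)|\lesssim\int\delta^2|\widehat{\psi G}|\le\Big(\int_{\R^2}(1+\delta)^{-4}\Big)^{1/2}\|\psi G\|_4.
\]
The last integral is at most $2\int_{\R^2}(1+|\xi|)^{-4}d\xi$, whatever the value of $\kappa$.
\end{proof}

\subsection{Concluding the proof of Proposition \ref{prop:contact}}

\begin{proof}
By Lemma \ref{lem:short}, we may choose $C_0\ge2$ so that $T\ge C_0\lambda$ forces $L\le r_0$. Then $d_x$ is smooth near $y$, and $\nabla v(y)=T\n$ with $\n=\nabla d_x(y)$. By \eqref{eq:gradv}, $\nabla\phi(y)\ne0$. Multiply $\phi$ by a constant so that $P(y)=1$, and use the coordinates \eqref{eq:chart}. Unless an argument is shown, functions are evaluated at $y$. Put
\[
w=\phi_1-T\phi.
\]

\emph{Step 1: reduction to a bound for $w$.} Lemma \ref{lem:laplace} gives
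\[
\Delta v=-\frac{2\lambda^2T\phi\,w}{|\nabla\phi|^2}+K|\nabla\phi|^2.
\]
The last term is $O(1)=O(\lambda/L)$, so we may assume that $\phi w>0$. Then $\phi$, $w$ and $\phi_1$ have the same sign, and $T|\phi|+|w|=|\phi_1|\le1$. In particular $|\nabla\phi|^2=1-\lambda^2\phi^2\ge\frac12$, and
\[
\Delta v\ge-4\lambda^2|w|-C.
\]
It remains to show that
\begin{equation}\label{eq:w}
|w|\lesssim\frac1{\lambda L}.
\end{equation}
If $TL\le16$, this follows from $|w|\le1$ and $\lambda\le T$. Assume from now on that $TL>16$.

\emph{Step 2: $w$ is controlled by a second derivative.} Since $\phi_{22}+\lambda^2\phi=-\phi_{11}$, the two components of \eqref{eq:gradv} are
\[
(\phi_{11}+\lambda^2\phi)\phi_1+\phi_{12}\phi_2=T,\qquad\phi_{12}\phi_1-\phi_{11}\phi_2=0.
\]
Eliminating $\phi_{12}$, we find
\[
\phi_{11}|\nabla\phi|^2+\lambda^2\phi\,\phi_1^2=T\phi_1=T\phi_1\big(|\nabla\phi|^2+\lambda^2\phi^2\big).
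\]
Thus $(\phi_{11}-T\phi_1)|\nabla\phi|^2=-\lambda^2\phi\,\phi_1w$, and
\[
(\partial_1-T)^2\phi=(\phi_{11}-T\phi_1)-Tw=-w\Big(T+\frac{\lambda^2\phi\,\phi_1}{|\nabla\phi|^2}\Big).
\]
As $\phi\,\phi_1>0$, we conclude that
\begin{equation}\label{eq:second}
T|w|\le|(\partial_1-T)^2\phi|.
\end{equation}

\emph{Step 3: the second derivative is small.} Put $r=\frac14\sqrt{L/T}$ and $\tau=Tr$. Then $r\le L/16$ and $\tau\ge1$. On the disc $|z|\le r$ we have $L/2\le d_x\le3L/2$, so the second derivatives of $d_x$ are $O(1/L)$ there. Hence $d_x(z)\le L+z_1+Cr^2/L$, and \eqref{eq:contact} gives
\[
\lambda|\phi(z)|\le e^{v(z)}\lesssim e^{Tz_1}\qquad(|z|\le r).
\]
So the function $G(\zeta)=\lambda e^{-\tau\zeta_1}\phi(r\zeta)$ is $O(1)$ on the unit disc.

In our coordinates the eigenvalue equation is $(\partial_1^2+\partial_2^2)\phi+\lambda^2q\phi=0$. Therefore $G$ solves the equation of Lemma \ref{lem:partial} with
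\[
\kappa^2=\tau^2+\lambda^2r^2\le2\tau^2,\qquad W(\zeta)=\frac{\lambda^2r}T\big(1-q(r\zeta)\big).
\]
By \eqref{eq:chart}, $\|W\|_{C^7}\lesssim\lambda^2r^2/T\le\lambda^2L/T^2\le1$. The lemma now yields
\[
\lambda r^2\,|(\partial_1-T)^2\phi|=|\partial_1^2G(0)|\lesssim1.
\]
With \eqref{eq:second}, this gives $|w|\lesssim1/(\lambda Tr^2)=16/(\lambda L)$, which is \eqref{eq:w}.
\end{proof}

\section{Anti-concentration}\label{sec:anti}

We now show that the amplitude at a random point is unlikely to be much smaller than the amplitude nearby. Call a contact \emph{steep} if $T\ge C_0\lambda$. Call a positive continuous function $\chi$ on $M$ \emph{admissible} for $\phi$ if
\begin{equation}\label{eq:admissible}
\chi(x)\le\big(1+(\lambda/T)^{1/4}\big)\chi(y)\qquad\text{for every steep contact }(x,y,T).
\end{equation}
The function $\chi\equiv1$ is admissible. Other weights are needed only for Theorem \ref{thm:chaos}(1).

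\begin{prop}\label{prop:anti}
For every admissible $\chi$ and every $T>0$,
\[
\int_{\{D>T\}}\chi\lesssim\frac{\lambda^2}{T^2}\int_M\chi.
\]
In particular, $\vol\{D>T\}\lesssim\lambda^2/T^2$.
\end{prop}

\subsection{The contact map}
Let $\Omega=\{y\notin S:\nabla v(y)\ne0\}$, and put $\n=\nabla v/|\nabla v|$ on $\Omega$. Consider the smooth map between three-dimensional manifolds
\[
\Psi:\Omega\times(0,\infty)\to M\times(0,\infty),\qquad\Psi(y,L)=\big(\exp_y(-L\,\n(y)),\,|\nabla v(y)|\big).
\]
By Proposition \ref{prop:contact}, a steep contact of length $L$ satisfies $(x,T)=\Psi(y,L)$. Let $\Gamma$ be the set of pairs $(y,L)$ that arise from steep contacts. It is the subset of $\Omega\times(0,r_0]$ on which $(x,T)=\Psi(y,L)$ satisfies $T\ge C_0\lambda$ and \eqref{eq:contact}, so it is relatively closed.

\begin{lem}\label{lem:cover}
The image $\Psi(\Gamma)$ contains every pair $(x,T)$ with $C_0\lambda\le T<D(x)$. If $(y,L)\in\Gamma$, then $D(y)=|\nabla v(y)|$.
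\end{lem}

\begin{proof}
If $D(x)>T$, then $v-Td_x$ is somewhere larger than its value at $x$. Its maximum is therefore attained at some $y\ne x$, and $(x,y,T)$ is a contact. This proves the first claim. For the second, \eqref{eq:contact} and the triangle inequality give $v(z)-v(y)\le Td(y,z)$ for all $z$. Hence $D(y)\le T=|\nabla v(y)|\le D(y)$.
\end{proof}

The factor $\frac12$ in the next lemma is the source of the exponent in Theorem \ref{thm:main}.

\begin{lem}\label{lem:jacobian}
Suppose that $\Gamma_y=\{L:(y,L)\in\Gamma\}$ is non-empty, and let $T=|\nabla v(y)|$. Then
\[
\int_{\Gamma_y}|\Jac\Psi(y,L)|\,dL\le\frac T2\Big(1+\frac{C\lambda}T\Big).
\]
\end{lem}

\begin{proof}
Let $e_1=\n(y)$, $e_2$ be an orthonormal frame at $y$, and let $v_{ik}$ be the components of $\nabla^2v(y)$. Put $\gamma(t)=\exp_y(-te_1)$. Let $j_0,j_1$ solve $j''+K(\gamma(t))j=0$, with $(j,j')(0)$ equal to $(1,0)$ and $(0,1)$ respectively.

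We have $\partial_L\Psi=(\dot\gamma(L),0)$. Moving $y$ in the direction $e_i$ changes $|\nabla v|$ at the rate $v_{1i}$. It changes $\gamma$ by the Jacobi field with initial value $e_i$ and initial derivative $-\nabla_{e_i}\n=-(v_{i2}/T)e_2$. The components of these two Jacobi fields normal to $\gamma$ are $-j_1v_{12}/T$ and $j_0-j_1v_{22}/T$. Therefore, with $j_0,j_1$ evaluated at $L\le r_0$,
\[
|\Jac\Psi(y,L)|=\frac{j_1}T\,|\det H|,\qquad
H=\begin{pmatrix}-v_{11}&-v_{12}\\-v_{12}&Tj_0/j_1-v_{22}\end{pmatrix}.
\]
For $x=\gamma(L)$, the Hessian of $d_x$ at $y$ is $\operatorname{diag}(0,j_0/j_1)$. Thus $H$ is the Hessian of $Td_x-v$ at $y$. If $L\in\Gamma_y$, then $H$ is positive semidefinite, and so
\begin{equation}\label{eq:jac}
-v_{11}\ge0,\qquad v_{22}\le\frac{Tj_0}{j_1},\qquad|\Jac\Psi(y,L)|\le-v_{11}\Big(j_0-\frac{j_1v_{22}}T\Big).
\end{equation}

Put $\Lambda=\max\Gamma_y$, $\eps=\lambda/T$ and $\alpha=\Lambda v_{22}/T$. We apply Proposition \ref{prop:contact} to the contact of length $\Lambda$. First, $\Lambda^2\lesssim\eps$, so $j_0(L)=1+O(\eps)$ and $j_1(L)=L(1+O(\eps))$ for $L\le\Lambda$. Second,
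\[
0\le-v_{11}=v_{22}-\Delta v\le\frac T\Lambda(\alpha+C\eps).
\]
This and \eqref{eq:jac} at $L=\Lambda$ show that $-C\eps\le\alpha\le1+C\eps$. Consequently, for $L\in\Gamma_y$,
\[
|\Jac\Psi(y,L)|\le\frac T\Lambda\,(\alpha+C\eps)\Big(1-\frac{\alpha L}\Lambda+C\eps\Big).
\]
The right-hand side is non-negative for all $L\in[0,\Lambda]$. Its integral over this interval is at most $T(\alpha-\alpha^2/2+C\eps)$, and $\alpha-\alpha^2/2\le\frac12$.
\end{proof}

\subsection{Concluding the proof of Proposition \ref{prop:anti}}

\begin{proof}
The function $\mu(T)=\int_{\{D>T\}}\chi$ is non-increasing and right-continuous. Put
\[
k(T)=\frac2{T\,\big(1+C_1(\lambda/T)^{1/4}\big)}.
\]
If $C_1=C_1(M,g)$ is large enough, then \eqref{eq:admissible} and Lemma \ref{lem:jacobian} give
\begin{equation}\label{eq:fibre}
\int_{\Gamma_y}k(T)\,\chi(x)\,|\Jac\Psi(y,L)|\,dL\le\chi(y),\qquad\text{where }(x,T)=\Psi(y,L).
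\end{equation}

Let $C_0\lambda\le T_1<T_2$, and let $\Gamma'$ be the part of $\Gamma$ on which $T_1<|\nabla v(y)|\le T_2$. By Lemma \ref{lem:cover}, the set $\Psi(\Gamma')$ contains all $(x,T)$ with $T_1<T\le T_2$ and $D(x)>T$. By the same lemma, $T_1<D(y)\le T_2$ whenever $(y,L)\in\Gamma'$. The area formula and \eqref{eq:fibre} now give
\begin{align*}
\int_{T_1}^{T_2}k(T)\mu(T)\,dT&\le\int_{\Gamma'}k(T)\,\chi(x)\,|\Jac\Psi(y,L)|\,dL\,dy\\
&\le\int_{\{T_1<D\le T_2\}}\chi=\mu(T_1)-\mu(T_2).
\end{align*}
Thus $\mu'\le-k\mu$ in the sense of distributions, and $\mu(T)\exp\int_{C_0\lambda}^Tk$ is non-increasing for $T\ge C_0\lambda$. Since $k(T)\ge\frac2T\big(1-C_1(\lambda/T)^{1/4}\big)$, we have
\[
\int_{C_0\lambda}^Tk\ge2\log\frac T{C_0\lambda}-8C_1.
\]
Hence $\mu(T)\lesssim(\lambda/T)^2\mu(C_0\lambda)$ for $T\ge C_0\lambda$. The trivial bound $\mu\le\int_M\chi$ completes the proof in this range, and it also covers $T<C_0\lambda$.
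\end{proof}

\section{Proofs of Theorems \ref{thm:main}--\ref{thm:chaos}}

\subsection{The doubling index and the orders of vanishing}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:ND}, the supremum in the statement is at most $2D(x)/\lambda+C$. For $t\ge2C$, apply Proposition \ref{prop:anti} with $T=\lambda t/4$. For $t<2C$ the bound is trivial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:orders}]
By \eqref{eq:nearS},
\[
\lim_{T\to\infty}T^2\vol\{|\nabla v|>T\}=\pi\sum_{p\in S}(m_p-1)^2.
\]
Since $|\nabla v|\le D$, Proposition \ref{prop:anti} bounds this limit by $C\lambda^2$.
\end{proof}

\subsection{Nodal measures}

\begin{proof}[Proof of Theorem \ref{thm:length}]
For every Borel set $E\subseteq M$, Proposition \ref{prop:anti} gives
\begin{equation}\label{eq:L1}
\int_ED\le\int_0^\infty\min\Big(\vol(E),\frac{C\lambda^2}{T^2}\Big)dT\lesssim\lambda\vol(E)^{1/2}.
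\end{equation}
Apply \eqref{eq:dong} with $\chi=(1-\lambda\,d(\cdot,E))_+$. We obtain
\[
2\V(\phi,E)\le\int_{E^*}(2\lambda+D)\lesssim\lambda\vol(E^*)^{1/2},
\]
which is (1). For (2), take $\chi\equiv1$ in \eqref{eq:exact}, discard the non-negative terms, and use $0\le\beta<\pi/4$.

Let $\nu$ be a weak limit as in (3). If $E$ is compact and $O$ is its open $\eta$-neighbourhood, then (1) gives
\[
\nu(E)\le\liminf_j\nu_{\phi_j}(O)\le C\vol(\overline O)^{1/2}.
\]
Letting $\eta\to0$ and using inner regularity, we get $\nu(E)\le C\vol(E)^{1/2}$ for every Borel set $E$. So $\nu$ has a density $\varrho$, and the choice $E=\{\varrho>t\}$ gives $\vol(E)\le C^2/t^2$.

Finally, let $\chi\ge0$ be smooth. Since $|X|\lesssim\lambda+D$, formulas \eqref{eq:exact} and \eqref{eq:L1} give
\[
\int\chi\,d\nu_\phi\ge\frac1\pi\int_M\chi-\frac{C\|\chi\|_{C^1}}\lambda.
\]
In the limit this shows that $\varrho\ge1/\pi$ almost everywhere.
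\end{proof}

\subsection{The chaotic case}

\begin{proof}[Proof of Theorem \ref{thm:chaos}(1)]
Let $\delta_j$ be the supremum of the lengths of the steep contacts of $\phi_j$, with $\delta_j=0$ if there are none. We claim that $\delta_j\to0$. Fix $\eta>0$. There is a finite family of discs such that every disc of radius $\eta/2$ contains one of them. Hence, for a steep contact with $L\ge\eta$, assumption \eqref{eq:nodecay} bounds the right-hand side of \eqref{eq:short} by $e^{o(\lambda_j)}$, uniformly in the contact. The left-hand side is at least $e^{\lambda_j\eta}$. For large $j$ this is impossible, and the claim follows.

Every steep contact of $\phi_j$ now has $L\lesssim\delta_j^{1/2}(\lambda_j/T)^{1/4}$, by Proposition \ref{prop:contact}. So any fixed smooth $\chi>0$ is admissible for $\phi_j$ once $j$ is large. Integrating Proposition \ref{prop:anti} in $T$, as in \eqref{eq:L1}, gives $\int_M\chi D\lesssim\lambda_j\int_M\chi$. By \eqref{eq:dong},
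\[
\limsup_j\int\chi\,d\nu_{\phi_j}\le C\int_M\chi,
\]
with $C$ independent of $\chi$. Thus $\varrho\le C$. The lower bound is part of Theorem \ref{thm:length}.

If $K<0$, a theorem of Dyatlov, Jin and Nonnenmacher \cite{DJN} gives, for every non-empty open $U$, a constant $c_U>0$ such that $\|\phi\|_{L^2(U)}\ge c_U\|\phi\|_{L^2(M)}$ for all eigenfunctions. (If $M$ is not orientable, apply it to the orientable double cover.) Elliptic estimates give $\sup_M|\phi|\lesssim\lambda\|\phi\|_{L^2(M)}$, and \eqref{eq:nodecay} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chaos}(2)]
For a $C^2$ function $f$ on the unit disc with $f(0)\ne0$, let $\Phi(f)$ be the value at the origin of
\[
\frac{|f|}{2(f^2+|\nabla f|^2)^{1/2}}+\sgn(f)\,\frac{\big((\nabla^2f+f\,\mathrm{Id})\nabla f\big)\cdot\nabla f}{2(f^2+|\nabla f|^2)^{3/2}}.
\]
Put $\Phi(f)=0$ if $f(0)=0$. By \eqref{eq:gradv}, for $x\notin Z$ and any frame at $x$,
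\[
\Phi(F_x)=\tfrac12\big(s+\lambda^{-1}\e\cdot\nabla v\big)(x).
\]
Therefore \eqref{eq:dong} reads
\begin{equation}\label{eq:local}
\int\chi\,d\nu_\phi=\int_M\chi(x)\,\Phi(F_x)\,dx+O\big(\|\nabla\chi\|_\infty/\lambda\big).
\end{equation}

Let $x$ be uniform in a non-empty open set $U$. Almost surely $F(0)\ne0$, so $\Phi$ is continuous at $F$. Hence $\Phi(F_x)\to\Phi(F)$ in distribution along our sequence. Moreover $|\Phi(F_x)|\le1+D(x)/\lambda$, so these variables are uniformly integrable by Proposition \ref{prop:anti}. It follows that $\Phi(F)$ is integrable and that
\[
\int_U\Phi(F_x)\,dx\longrightarrow\vol(U)\,\E[\Phi(F)].
\]
For smooth $\chi\ge0$, apply this to $U=\{\chi>t\}$ and integrate in $t$, using \eqref{eq:L1} for domination. By \eqref{eq:local}, and since the measures $\nu_{\phi_j}$ have bounded mass, $\nu_{\phi_j}\to\E[\Phi(F)]\vol$ weakly.

It remains to identify the constant. Almost surely $\Delta F+F=0$, and \eqref{eq:dong} holds for $F$ and compactly supported $\chi$, with the same proof. Take expectations. By stationarity the term containing $\nabla\chi$ vanishes, so $\E[\Phi(F)]$ is the expected nodal length of $F$ per unit area. The variables $F(0),\partial_1F(0),\partial_2F(0)$ are independent, with variances $1,\frac12,\frac12$. The Kac--Rice formula \cite{AW} gives
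\[
\E[\Phi(F)]=\frac{\E|\nabla F(0)|}{\sqrt{2\pi}}=\frac1{2\sqrt2}.\qedhere
\]
\end{proof}

\appendix

\section{Extremal case: spherical harmonics}\label{sec:sphere}

Let $M$ be the round unit sphere, with colatitude $\theta$ and longitude $\varphi$, and take
\[
\phi=\sin^\ell\theta\,\cos\ell\varphi,\qquad\lambda^2=\ell(\ell+1).
\]
The nodal set consists of $2\ell$ equally spaced meridians. As $\ell\to\infty$, the nodal measures converge to the measure with density
\[
\varrho=\frac1{\pi\sin\theta}.
\]
This density has infimum $1/\pi$, and $\vol\{\varrho>t\}$ has order $t^{-2}$ for large $t$. So both bounds in Theorem \ref{thm:length}(3) are attained. A polar cap of radius $r$ contains nodal length $2\ell r$, so the exponent $1/2$ in Theorem \ref{thm:length}(1) is optimal as well.

Next let $r=1/\lambda$, and let $x$ have colatitude $\theta\in[10r,1/10]$. On $B(x,r)$ we have $|\phi|\le\sin^\ell(\theta+r)$. The disc $B(x,2r)$ contains an arc of length $r$ of the parallel at colatitude $\theta+3r/2$. This arc spans more than $\pi/\ell$ in longitude, so $|\cos\ell\varphi|=1$ somewhere on it. Hence
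\[
N(x,1/\lambda)\ge\ell\log\frac{\sin(\theta+3r/2)}{\sin(\theta+r)}\gtrsim\frac1\theta.
\]
Thus $\vol\{N(\cdot,1/\lambda)>t\}\gtrsim t^{-2}$ for $C\le t\le c\lambda$, and the second moment of the doubling index is at least $c\log\lambda$ for large $\lambda$. This shows that Theorem \ref{thm:main} is sharp.

Finally, Theorem \ref{thm:length}(2) says that every real spherical harmonic of degree $\ell\ge1$ has nodal length at least $4\sqrt{\ell(\ell+1)}$. The zonal harmonic vanishes on $\ell$ parallels, with colatitudes $\theta_k=\pi k/\ell+O(1/\ell)$. Its nodal length is $2\pi\sum_k\sin\theta_k=4\ell+O(1)$. The least nodal length in degree $\ell$ is therefore $4\ell+O(1)$. On the flat torus $\R^2/(2\pi\mathbb Z)^2$, the eigenfunctions $\cos kx_1$ give equality in Theorem \ref{thm:length}(2).

\end{document}
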